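\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}\ }
\newcommand{\enp}{\hfill$\Box$\medskip}

\title{Line Transversals of\\ Pairwise Intersecting Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cA$ and $\cB$ be finite families of convex sets in $\R^3$ such that
every member of $\cA$ meets every member of $\cB$. We prove that some line
meets at least $\gamma|\cA|$ members of $\cA$ or at least $\gamma|\cB|$
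members of $\cB$, where $\gamma>0$ is an absolute constant.

In particular, a positive fraction of any finite family of pairwise
intersecting convex sets in $\R^3$ can be pierced by one line. This
confirms a conjecture that originates in the work of
Mart\'{\i}nez-Sandoval, Rold\'an-Pensado and Rubin. The main step is a
Ramsey type theorem: every sufficiently large square array of points in
$\R^3$ has many rows, or many columns, whose convex hulls are met by a
common line.
\end{abstract}

\section{Introduction}

Let $\cF$ be a family of convex sets in $\R^d$. A {\it transversal} of $\cF$
is an affine flat that meets all members of $\cF$. By Helly's theorem, the
existence of a point transversal is decided by the subfamilies of size
$d+1$. For flats of positive dimension the problem is no longer convex, and
this is one reason to look for Helly type theorems under topological
hypotheses. Kalai and Meshulam \cite{KM08}, extending a theorem of Amenta,
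used a bound on the Leray numbers of projections to treat families whose
intersections split into a bounded number of contractible pieces. Colin de
Verdi\`ere, Ginot and Goaoc \cite{CGG14} developed this method and applied
it to line transversals of special families, such as disjoint unit balls.

For lines and arbitrary convex sets in $\R^3$ no bound on Leray numbers is
possible. There is no Helly theorem \cite{HM04}, no fractional Helly theorem
\cite{AKMM02}, and no weak $\varepsilon$-net theorem \cite{CGH24}. One
positive statement was nevertheless expected to hold. Call two families
$\cA,\cB$ {\it cross-intersecting} if $A\cap B\neq\emptyset$ for all
$A\in\cA$ and $B\in\cB$. Mart\'{\i}nez-Sandoval, Rold\'an-Pensado and Rubin
\cite{MRR20} asked whether one of any two cross-intersecting families of
convex sets in $\R^3$ can be pierced by a bounded number of lines. This led
to the conjecture that a single line meets a positive fraction of one of the
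families, and in particular a positive fraction of any pairwise intersecting
family (see \cite{B21,BDPV25,BK22}).

Montejano and Karasev \cite{MK11} showed that if $|\cA|=|\cB|=3$, then one
of the families has a line transversal. B\'ar\'any \cite{B21} proved the
conjecture for pairwise intersecting cylinders. The closest earlier result
that we know of is the following \cite{BDPV25}.

\begin{theorem}[B\'ar\'any, Dillon, P\'alv\"olgyi and Varga]
Let $\cA,\cB$ be finite cross-intersecting families of convex sets in
$\R^3$. If the members of $\cA$ lie in parallel planes, and so do the
members of $\cB$, then one of the families has a line transversal.
\end{theorem}

\noindent
We prove the conjecture in full generality.

\begin{theorem}
\label{main}
There exists $\gamma>0$ such that for any finite cross-intersecting families
$\cA,\cB$ of convex sets in $\R^3$, some line meets at least $\gamma|\cA|$
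members of $\cA$ or at least $\gamma|\cB|$ members of $\cB$.
\end{theorem}

\noindent
Taking $\cA=\cB$ gives

\begin{corollary}
\label{pairwise}
If $\cF$ is a finite family of pairwise intersecting convex sets in $\R^3$,
then some line meets at least $\gamma|\cF|$ members of $\cF$.
\end{corollary}

Part of the argument works in all dimensions. Call a triple $(d,k,l)$ of
positive integers {\it admissible} if $d\geq kl$ or $(d,k,l)=(3,2,2)$.
Theorem \ref{main} is the exceptional, and by far the hardest, case of the
next result.

\begin{theorem}
\label{high}
Let $(d,k,l)$ be admissible. There exists $\gamma_d>0$ such that for any
finite cross-intersecting families $\cA,\cB$ of convex sets in $\R^d$, some
flat of codimension $k$ meets at least $\gamma_d|\cA|$ members of $\cA$, or
some flat of codimension $l$ meets at least $\gamma_d|\cB|$ members of $\cB$.
\end{theorem}

Thus a positive fraction of any finite pairwise intersecting family of
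convex sets in $\R^d$ is met by a flat of codimension
$\lfloor\sqrt d\rfloor$. We also answer the original question of
\cite{MRR20} when one of the two families has bounded complexity.

\begin{theorem}
\label{bounded}
Let $\cA,\cB$ be finite cross-intersecting families of convex sets in $\R^3$.
\begin{itemize}
\item[(i)] One of the families can be pierced by $O(\log(|\cA|+|\cB|))$ lines.
\item[(ii)] If the members of $\cA$ are semialgebraic of description
complexity at most $s$, then one of the families can be pierced by $C(s)$
lines.
\end{itemize}
\end{theorem}

\noindent
We do not know whether the logarithm in (i) can be removed. Our proof uses
compactness and gives no explicit value of $\gamma$.

These theorems follow from a statement about arrays of points. An
$N\times N$ {\it array} in $\R^d$ is an indexed family
$(p_{ab})_{1\leq a,b\leq N}$. By a transversal of a set of rows, or of a set
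of columns, we mean a transversal of their convex hulls.

\begin{theorem}
\label{array}
Let $(d,k,l)$ be admissible. For every $m$ there exists $N$ such that every
$N\times N$ array in $\R^d$ has $m$ rows with a transversal of codimension
$k$, or $m$ columns with a transversal of codimension $l$.
\end{theorem}

\noindent {\bf Example:} Let $p_{ab}=(t_a,u_b,t_au_b)$. The rows and the
columns lie on lines from the two rulings of the quadric $z=tu$, so each
column spans a transversal of all the rows. Perturbing the points destroys
these transversals, but it also gives the rows and columns some thickness.
Theorem \ref{array} asserts that in one of the two directions the gain
outweighs the loss. We will see that such perturbed quadrics are the only
real obstacle in the proof.

\medskip
The proof of Theorem \ref{array} uses Ramsey's theorem to pass to a
homogeneous array whose coordinates grow very fast. This kind of reduction
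was used for point sequences by Bukh, Loh and Nivasch \cite{BLN17} and by
P\'or \cite{P18}. It is described in Section \ref{s:ind}. In Section
\ref{s:rc} we show that a homogeneous counterexample lies very close to a
quadric, and then rule it out by comparing chords in plane sections, in the
spirit of \cite{BDPV25}. Theorems \ref{main}, \ref{high} and \ref{bounded}
are deduced in Section \ref{s:frac}.

\section{Indiscernible Arrays}
\label{s:ind}

Fix an admissible triple $(d,k,l)$ and an integer $m$. Call an array {\it
bad} if no $m$ of its rows have a transversal of codimension $k$, and no $m$
of its columns have a transversal of codimension $l$. Throughout Sections
\ref{s:ind} and \ref{s:rc} we assume, for contradiction, that there are
arbitrarily large bad arrays.

Subarrays of a bad array are bad. Badness is an open condition, because the
flats of a given dimension that meet a compact set form a compact family.
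We may therefore assume that all coordinates in each of our bad arrays are
algebraically independent over $\Q$.

The product Ramsey theorem \cite{GRS90} states that if the $r\times s$
subarrays of a sufficiently large array are colored with a fixed number of
colors, then there is a large subarray all of whose $r\times s$ subarrays
have the same color. Color subarrays by the truth values of finitely many
first order formulas, and apply the compactness theorem. This yields

\begin{proposition}
\label{exist}
There exist a model $\K$ of the theory of $(\R,+,\cdot,<,\exp)$ and an array
$(p_{ab})_{a,b\in\Q}$ of points in $\K^d$ such that
\begin{itemize}
\item[(a)] every finite subarray is bad;
\item[(b)] the coordinates of the entries are algebraically independent over
$\Q$;
\item[(c)] the truth value of a formula in the entries $p_{a_ib_j}$, where
$a_1<\cdots<a_r$ and $b_1<\cdots<b_s$, does not depend on the choice of
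these indices.
\end{itemize}
\end{proposition}

Property (c) is called {\it indiscernibility}. Likewise, a sequence is
indiscernible if all its increasing tuples of a given length satisfy the
same formulas. An indiscernible sequence in $\K$ is constant or strictly
monotone. The exponential function will only be used to take logarithms.

For $x,y\in\K$ write $x\lesssim y$, or $x=O(y)$, if $|x|\leq n|y|$ for some
integer $n$. Write $x\ll y$, or $x=o(y)$, if $n|x|\leq|y|$ for all integers
$n$. Write $x\asymp y$ if $x\lesssim y\lesssim x$, and $x\approx y$ if
$x=(1+o(1))y$. These relations are countable unions or intersections of
formulas, so (c) applies to them. An element $x=O(1)$ is called {\it
finite}. It determines a real number, its standard part.

We will {\it shrink} the array finitely many times, by restricting both
indices to an open interval $I\subset\Q$. A {\it constant} is an element of
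$\K$ that is definable from entries with both indices outside $I$. Property
(c) remains valid for formulas that involve constants.

We identify $p_{ab}$ with the vector $(1,p_{ab})\in\K^{d+1}$, and allow it
to be rescaled by a positive factor. A {\it form} is a linear or quadratic
form on $\K^{d+1}$ with constant coefficients. By (c), a form has the same
sign at all entries. Let $K_a$ be the cone of nonzero nonnegative
combinations of the entries of row $a$ in a finite set of columns. This set
is always taken to include all the columns named in the argument at hand. By
(a), no subspace of codimension $k$ meets $m$ of the cones $K_a$.

\begin{lemma}
\label{stretch}
Let $(x_s)$ be a nonconstant indiscernible sequence in $\K$, indexed by an
interval of $\Q$. Then for $r<s<s'<r'$
$$\frac{x_s-x_r}{x_{r'}-x_s}\ll\frac{x_{s'}-x_r}{x_{r'}-x_{s'}}~.$$
In particular, the differences $x_{s'}-x_s$ are not all of the same order
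of magnitude.
\end{lemma}

\pf{Proof} We may assume that the sequence is increasing. Let $\chi>1$ be
the right side divided by the left side, and suppose that $\chi$ is finite.
Its standard part $\sigma$ does not depend on the indices. Inserting an
index between $s$ and $s'$ gives $\sigma=\sigma^2$, so $\sigma=1$. Since
$$\chi-1=\frac{(x_{s'}-x_s)(x_{r'}-x_r)}{(x_s-x_r)(x_{r'}-x_{s'})}~,$$
it follows that $x_{s'}-x_s\ll x_s-x_r$ and $x_{s'}-x_s\ll x_{r'}-x_{s'}$.
For five terms $y_1<\cdots<y_5$ of the sequence this gives
$y_3-y_2\ll y_4-y_3\ll y_3-y_2$, a contradiction. \enp

Let $\varphi$ be the ratio of two forms of equal degree that do not vanish
at the entries, and write $\varphi(a,b)=\varphi(p_{ab})$. We say that
$\varphi$ is
\begin{itemize}
\item {\it steady} if $\varphi(a,b)\asymp\varphi(a',b')$ for all $a,b,a',b'$;
\item {\it $a$-increasing} if $\varphi(a,b)\ll\varphi(a',b')$ whenever
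$a<a'$, for all $b,b'$;
\item {\it $b$-increasing} if $\varphi(a,b)\ll\varphi(a',b')$ whenever
$b<b'$, for all $a,a'$.
\end{itemize}

\begin{lemma}
\label{types}
If $\varphi$ is not steady, then one of $\varphi,1/\varphi$ is
$a$-increasing or $b$-increasing.
\end{lemma}

\pf{Proof} Call a move from $(a,b)$ to $(a',b')$ with $a<a'$ {\it rising} if
$b<b'$, and {\it falling} if $b>b'$. By (c), whether a move increases,
decreases or preserves the order of magnitude of $\varphi$ depends only on
its kind. Any two positions can be moved to a common position by rising
moves, and also by falling moves. As $\varphi$ is not steady, neither kind
preserves the order of magnitude. We may assume that rising moves increase
it.

If $a<a'$, then $(a',b')$ is reached from $(a,b)$ by a rising move followed
by a falling one. If $b<b'$, it is reached by a rising move followed by the
reverse of a falling one. Hence $\varphi$ is $a$-increasing if falling moves
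increase the order of magnitude, and $b$-increasing otherwise. \enp

\noindent {\bf Remark:} If $\varphi\asymp c$ at one entry, with $c$ a
constant, then this holds at all entries and $\varphi$ is steady. Consider a
nontrivial combination, with constant coefficients, of forms no two of which
have a steady ratio. It follows that one of its terms, the same at all
entries, is infinitely larger than each of the others. We call it the {\it
dominant term}.

\medskip
The next lemma is a variant of the universality theorem of P\'or \cite{P18}.

\begin{lemma}
\label{basis}
Let $W$ be the space of all linear forms, or of all quadratic forms, on
$\K^{d+1}$. After shrinking, $W$ has a basis of forms that do not vanish at
the entries, and no two of which have a steady ratio.
\end{lemma}

\pf{Proof} Let $n=\dim W$ and $q_s=p_{ss}$. By (b), no nonzero element of
$W$ vanishes at $n$ of the points $q_s$. Choose indices
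$$l_1<\cdots<l_{n-1}<r_{n-1}<\cdots<r_1~.$$
For $1\leq j\leq n$ let $w_j\in W$ be a nonzero element that vanishes at
$q_{l_1},\ldots,q_{l_{j-1}}$ and at $q_{r_1},\ldots,q_{r_{n-j}}$, with
coefficients definable from these points. The $w_j$ form a basis, since
$w_j(q_{l_j})\neq0$ while $w_{j'}(q_{l_j})=0$ for $j'>j$.

Fix $j<n$. The forms $w_j$ and $w_{j+1}$ share $n-2$ prescribed zeros. Let
$f,g$ be a basis, definable from these zeros, of the pencil of forms that
vanish there. As $s$ ranges over the interval between the shared left zeros
and the shared right zeros, $x_s=f(q_s)/g(q_s)$ is a well defined,
nonconstant indiscernible sequence. This interval contains $l_j$ and
$r_{n-j}$, and for some $c\neq0$ independent of $s$
$$\frac{w_{j+1}(q_s)}{w_j(q_s)}=c\,\frac{x_s-x_{l_j}}{x_{r_{n-j}}-x_s}~.$$
Shrink to $(l_{n-1},r_{n-1})$. By Lemma \ref{stretch}, the order of
magnitude of each ratio $w_{j+1}/w_j$ strictly increases along the diagonal.
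The same then holds for $w_{j'}/w_j$ whenever $j'>j$. \enp

\section{Transversals of Rows and Columns}
\label{s:rc}

Let $z_0,\ldots,z_d$ be a basis of linear forms as in Lemma \ref{basis},
with signs chosen so that they are positive at the entries. Write
$z\prec_a z'$ if $z'/z$ is $a$-increasing, and $z\prec_b z'$ if it is
$b$-increasing. These are partial orders. By Lemma \ref{types}, any two of
the basis forms are comparable in exactly one of them.

\begin{lemma}
\label{chain}
No $\prec_b$-chain has $k+1$ elements, and no $\prec_a$-chain has $l+1$
elements.
\end{lemma}

\pf{Proof} Suppose that $z_0\prec_b\cdots\prec_b z_k$. Choose a row $a_0$
and columns $b_0<c_1<b_1<\cdots<c_k<b_k$. Multiply the $z_j$ by positive
elements of $\K$ so that $z_j/z_{j-1}=1$ at $p_{a_0c_j}$. Then for every row
$a$, the coordinate $z_j$ of $p_{ab_j}$ is infinitely larger than the other
coordinates among $z_0,\ldots,z_k$. Hence a positive combination of
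$p_{ab_0},\ldots,p_{ab_k}$ satisfies $z_0=\cdots=z_k=1$. The subspace
$\{z_0=\cdots=z_k\}$ has codimension $k$ and meets every $K_a$, a
contradiction. The second statement is symmetric. \enp

As in the proof of the Erd\H{o}s--Szekeres theorem, label each basis form by
the sizes of the longest $\prec_a$-chain and the longest $\prec_b$-chain
that end at it. Distinct forms get distinct labels, so $d+1\leq kl$. This
proves Theorem \ref{array} when $d\geq kl$.

From now on $(d,k,l)=(3,2,2)$. All four labels occur, and we number the
forms so that $z_0,z_1,z_2,z_3$ have the labels $(1,1),(2,1),(1,2),(2,2)$.
Then
\begin{equation}
\label{grid}
\begin{array}{lll}
t=z_1/z_0~, & t'=z_3/z_2 & \text{are $a$-increasing,}\\
u=z_2/z_0~, & u'=z_3/z_1 & \text{are $b$-increasing.}
\end{array}
\end{equation}
Put $\rho=t'/t=u'/u$. Transposing the array and exchanging $z_1$ with $z_2$
preserves this setting, and this is what we mean below by {\it symmetry}. We
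normalize vectors by $z_0=1$, so that $(t,u,z_3)$ are affine coordinates and
$K_a$ is identified with a convex hull. The main ingredient in the proof of
Theorem \ref{array} is the following normal form.

\begin{proposition}
\label{normal}
After shrinking, the basis can be chosen so that (\ref{grid}) holds and, with
$Q=z_0z_3-z_1z_2=z_3-tu$,
\begin{itemize}
\item[(i)] $t(a,b)\approx t(a,b')$ and $u(a,b)\approx u(a',b)$ for all
$a,a',b,b'$;
\item[(ii)] $0\neq Q=o(tu)$ at all entries;
\item[(iii)] $Q/(t^iu^j)$ is not steady, for all $0\leq i,j\leq2$.
\end{itemize}
\end{proposition}

In the rest of the section, the absence of transversals is used only through
the next lemma and its analogue for columns.

\begin{lemma}
\label{between}
Let $f,g,h$ be independent linear forms, with $h>0$ at the entries. Their
coefficients may be defined from constants and from entries in rows outside
an interval $I_0$. Let $a_1<a<a_2$ lie in $I_0$, and let $y_1\in K_{a_1}$,
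$y\in K_a$, $y_2\in K_{a_2}$ lie in the plane $\{f=0\}$. Then $(g/h)(y)$ lies
strictly between $(g/h)(y_1)$ and $(g/h)(y_2)$.
\end{lemma}

\pf{Proof} For $a\in I_0$ let $S_a$ be the set of values of $g/h$ on
$K_a\cap\{f=0\}$. It is a closed interval, nonempty by indiscernibility. If
two of these intervals meet then every two do, so any $m$ of them have a
common point $c$. The line $\{f=0,~g=ch\}$ then meets $m$ rows, which is
impossible. Hence the intervals are pairwise disjoint, and by
indiscernibility they are arranged monotonically. \enp

We first show that the array lies near a quadric.

\begin{proposition}
\label{near}
After shrinking, $t(a,b)\approx t(a,b')$, $u(a,b)\approx u(a',b)$ and
$\rho(a,b)\approx\rho(a',b')$ for all $a,a',b,b'$.
\end{proposition}

\pf{Proof} Fix indices $L<R$, and call the indices in $(L,R)$ {\it inner}.
Let $\tau,\tau',\upsilon,\upsilon'$ be the logarithms of $t,t',u,u'$. For
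$L\leq b<b'\leq R$ put
$$\Phi_a(b,b')=\tau'(a,b')-\tau(a,b)~.$$
Further, let
$$c(a)=\tau'(a,R)-\tau(a,L)~,\qquad c'(b)=\upsilon'(R,b)-\upsilon(L,b)~.$$
We will apply Lemma \ref{between} with $f=z_2-Uz_0$ and $g/h=u'$.

Let $b<b_0<b'$ and $U=u(a_0,b_0)$, and let $a\neq a_0$. By (\ref{grid}),
$u(a,b)\ll U\ll u(a,b')$. The point $y=(1-\lambda)p_{ab}+\lambda p_{ab'}$
with $u(y)=U$ therefore has $\lambda\approx U/u(a,b')$, and
$$u'(y)=\frac{u'(a,b)+\theta\,u'(a,b')}{1+\theta}~,\qquad\text{where }~
\theta=\frac{\lambda\,t(a,b')}{(1-\lambda)\,t(a,b)}~.$$
Choose columns $b<b^-<b_0<b^+<b'$. In any row, the segment between the
columns $b^-$ and $b^+$ crosses the plane $\{u=U\}$, and $u'$ is monotone
along it. Apply Lemma \ref{between} to $y$ and to these crossing points in
two rows on either side of $a$. Since $u'$ is $b$-increasing, we get
$u'(a,b)\ll u'(y)\ll u'(a,b')$. This forces $\theta\ll1$ and
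$u'(y)\approx\theta\,u'(a,b')$, that is
\begin{equation}
\label{cross}
\upsilon'(y)=\log U+\Phi_a(b,b')+o(1)~.
\end{equation}

Now let $a_1<a<a_2$ be inner, and put
$\delta(a_1,a_2)=1+|c(a_2)-c(a_1)|$. Take $a_0\notin[a_1,a_2]$, and compare
$y$ with the points of the plane $\{u=U\}$ on the segments between the
columns $L,R$ in the rows $a_1,a_2$. By Lemma \ref{between} and
(\ref{cross}), every $\Phi_a(b,b')$ lies between $c(a_1)$ and $c(a_2)$, up
to $o(1)$. Taking the differences $\Phi_a(L,R)-\Phi_a(b,R)$ and
$\Phi_a(L,R)-\Phi_a(L,b)$ we obtain, for all inner $b$,
\begin{equation}
\label{rowosc}
\tau(a,b)-\tau(a,L)\lesssim\delta(a_1,a_2)~,\qquad
\tau'(a,b)-\tau'(a,R)\lesssim\delta(a_1,a_2)~.
\end{equation}
By symmetry, if $b_1<b<b_2$ are inner and
$\delta'=\delta'(b_1,b_2)=1+|c'(b_2)-c'(b_1)|$, then for all inner $a$
\begin{equation}
\label{colosc}
\upsilon(a,b)-\upsilon(L,b)\lesssim\delta'~,\qquad
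\upsilon'(a,b)-\upsilon'(R,b)\lesssim\delta'~.
\end{equation}

We next compare $c$ with $c'$. Let $a_1<a<a_2$ and $b_1<b<b_2$ be inner. The
sequence $u(\cdot,b)$ is monotone, so there is an inner
$a_0\notin[a_1,a_2]$ such that $U=u(a_0,b)\leq u(a_\nu,b)$ for $\nu=1,2$. The
segment from $p_{a_\nu L}$ to $p_{a_\nu b}$ meets $\{u=U\}$ at a point where
$u'\leq u'(a_\nu,b)$. By Lemma \ref{between}, (\ref{cross}) and
(\ref{colosc}),
$$c(a)\leq\max_{\nu=1,2}\upsilon'(a_\nu,b)-\upsilon(a_0,b)+o(1)
=c'(b)+O(\delta')~.$$
Choosing $a_0$ on the other side of $[a_1,a_2]$, and using the segments from
$p_{a_\nu b}$ to $p_{a_\nu R}$, gives the reverse inequality. Thus
$c(a)=c'(b)+O(\delta')$ for every inner $a$. Consequently
$\delta(a_1,a_2)\lesssim\delta'(b_1,b_2)$ for all inner $a_1<a_2$ and
$b_1<b_2$, and by symmetry the reverse also holds.

All the quantities $\delta$ and $\delta'$ therefore have the same order of
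magnitude. If they were infinite, then all differences of the indiscernible
sequence $c(a)$ would have the same order, contradicting Lemma
\ref{stretch}. So they are finite. Shrink to $(L,R)$. By (\ref{rowosc}) and
(\ref{colosc}),
$$t(a,b)\asymp t(a,b')~,\qquad u(a,b)\asymp u(a',b)~,\qquad
\log\rho(a,b)=c(a)+O(1)~,$$
and in particular $\rho$ is steady.

Finally, for $a<a'$ and $b<b'$ consider the three ratios $t(a,b')/t(a,b)$,
$u(a',b)/u(a,b)$ and $\rho(a',b')/\rho(a,b)$. Each has a positive standard
part $\sigma$ that does not depend on the indices. Inserting intermediate
indices gives $\sigma=\sigma^2$, so $\sigma=1$. Since any two positions can
be moved to a common one by rising moves, the proposition follows. \enp

\pf{Proof of Proposition \ref{normal}} Divide $z_3$ by one value of $\rho$,
and shrink so that this value is a constant. By Proposition \ref{near}, the
form $Q_0=z_0z_3-z_1z_2$ now satisfies $Q_0=o(z_1z_2)$ at all entries. Let
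$\mathcal{M}$ be the set of the nine quadratic monomials in $z_0,\ldots,z_3$
other than $z_0z_3$. Up to factors $1+o(1)$, their values are the nine
products $t^iu^j$ with $0\leq i,j\leq2$. By (\ref{grid}) and Proposition
\ref{near}, no two of them have a steady ratio.

Let $w_1,\ldots,w_{10}$ be a basis of the quadratic forms as in Lemma
\ref{basis}. Considering dominant terms, we see that each member of
$\mathcal{M}$ has a steady ratio with one of the $w_n$, and different
members with different $w_n$. Let $Q$ be the remaining basis element. It has
a steady ratio with no member of $\mathcal{M}$, and so it is not in their
span. After multiplying it by a constant we may write
$$Q=Q_0+\sum_{M\in\mathcal{M}}c_MM~.$$
The combination $Q_0=Q-\sum c_MM$ has a dominant term. Hence $Q$ and all the
$c_MM$ are $O(Q_0)=o(z_1z_2)$ at all entries.

It remains to find linear forms $\tilde z_i\approx z_i$ with
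$Q=\tilde z_0\tilde z_3-\tilde z_1\tilde z_2$. Let $G$ and $G+E$ be the
symmetric matrices of $Q_0$ and $Q$. At any entry let
$D=\mathrm{diag}(z_0,\ldots,z_3)$. Then $DGD=z_1z_2(G+o(1))$ and
$DED=z_1z_2\cdot o(1)$, so
$$D^{-1}(G^{-1}E)D=(DGD)^{-1}(DED)=o(1)~.$$
Thus the principal square root $S$ of $\mathrm{Id}+G^{-1}E$ is defined, and
$D^{-1}SD=\mathrm{Id}+o(1)$. Here we use that over $\R$ the principal square
root is semialgebraic, commutes with conjugation, and is continuous at the
identity. Since $S$ is a polynomial in $G^{-1}E$, we have
$S^TGS=GS^2=G+E$. The forms $\tilde z=Sz$ therefore satisfy $Q_0(\tilde z)=Q$
and $\tilde z_i\approx z_i$ at all entries. Replacing $z$ by $\tilde z$
preserves (\ref{grid}), and gives (i), (ii) and (iii). \enp

\pf{Proof of Theorem \ref{array}} We derive a contradiction from Proposition
\ref{normal}. Fix new indices $L<R$, call the indices in $(L,R)$ inner, and
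put $t_a=t(a,L)$ and $u_b=u(L,b)$. For two points $p,\tilde p$ whose
coordinates $t$ and $u$ differ by $\Delta t$ and $\Delta u$,
\begin{equation}
\label{chord}
Q\bigl((1-\lambda)p+\lambda\tilde p\bigr)=
(1-\lambda)Q(p)+\lambda Q(\tilde p)+\lambda(1-\lambda)\,\Delta t\,\Delta u~.
\end{equation}
By (i) and (ii), it follows that $Q=o(tu)$ along any segment that joins two
entries of the same row or of the same column.

{\it Step 1: the long chords.} The {\it long chord} of row $a$ is the
segment from $p_{aL}$ to $p_{aR}$. On it $Q=\sum_{n=0}^2c_n(a)u^n$ is a
polynomial in $u$. For inner $b$, two nonzero terms $c_n(a)u_b^n$ cannot
have the same order of magnitude: by indiscernibility this would hold for
all inner $b$, whereas $u_b\ll u_{b'}$ for $b<b'$. So there is an exponent
$j$, independent of the inner indices $a,b$, such that
$Q\asymp c_j(a)u_b^j$ at all points of the long chord with $u\asymp u_b$.
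(If all $c_n(a)$ vanish, any $j$ will do.) The long chords of the columns
determine an exponent $i$ in the same way.

Exchange $z_0$ with $z_1$ and $z_2$ with $z_3$, and reverse the order of the
rows. This preserves the conclusions of Proposition \ref{normal}. It
replaces $t$ by $1/t$, $u$ by $u'\approx u$, and the function $Q$ by
$-Q/t^2$. Hence it replaces $(i,j)$ by $(2-i,j)$. Using this operation and
its symmetric counterpart, we may assume that $i,j\in\{0,1\}$.

Put $\mu(a,b)=t_a^iu_b^j$. We have obtained indiscernible sequences
$\alpha(a)\geq0$ and $\beta(b)\geq0$ such that, for inner $a$ and $b$,
\begin{equation}
\label{long}
\begin{array}{ll}
Q\asymp\alpha(a)\,\mu(a,b)&
\text{on the long chord of row $a$, where $u\asymp u_b$~;}\\
Q\asymp\beta(b)\,\mu(a,b)&
\text{on the long chord of column $b$, where $t\asymp t_a$~.}
\end{array}
\end{equation}
On a plane $\{u=U\}$ the function $Q/t^i$ equals $(z_3-Uz_1)/z_i$, because
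$i\in\{0,1\}$. So Lemma \ref{between} applies to it. By symmetry, the
analogue for columns applies to $Q/u^j$ on the planes $\{t=T\}$. Note also
that $t\approx t_a$ throughout $K_a$.

{\it Step 2: the long chords control the short ones.} Let $a_1<a<a_2$ and
$b<b'$ be inner, and put $\alpha^*=\max\{\alpha(a_1),\alpha(a_2)\}$. On the
segment from $p_{ab}$ to $p_{ab'}$, write $Q$ as a quadratic polynomial in
$v=u/u_{b'}$. The segment contains the points with
$v=\frac14,\frac12,\frac34$. Compare each of them with the long chords of
the rows $a_1,a_2$ in the same plane $\{u=U\}$. Lemma \ref{between} and
(\ref{long}) show that $Q\lesssim\alpha^*\mu(a,b')$ at all three points.

By interpolation, the same bound holds for the coefficients of the
polynomial. The entry $p_{ab'}$ has $v\approx1$, and by (\ref{chord}) the
leading coefficient is $-u_{b'}^2\Delta t/\Delta u\approx-u_{b'}\Delta t$.
Therefore
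$$Q(a,b')\lesssim\alpha^*\mu(a,b')~,\qquad
u_{b'}\bigl(t(a,b')-t(a,b)\bigr)\lesssim\alpha^*\mu(a,b')~.$$
By symmetry, for inner $b_1<b<b_2$ and $a<a'$, and with
$\beta^*=\max\{\beta(b_1),\beta(b_2)\}$,
\begin{equation}
\label{short}
Q(a',b)\lesssim\beta^*\mu(a',b)~,\qquad
t_{a'}\bigl(u(a',b)-u(a,b)\bigr)\lesssim\beta^*\mu(a',b)~.
\end{equation}

{\it Step 3: the entries control the long chords.} Let $a_1<a<a_2<a_0$ and
$b_1<b<b_2$ be inner, and put $U=u(a_0,b)$. Let $\nu\in\{1,2\}$. By
(\ref{short}), and since $i\leq1$ and $t_{a_\nu}\leq t_{a_0}$,
$$U-u(a_\nu,b)\lesssim\beta^*t_{a_0}^{i-1}u_b^j
\leq\beta^*t_{a_\nu}^{i-1}u_b^j~.$$
One of the two segments from $p_{a_\nu b}$ to $p_{a_\nu L}$ and to
$p_{a_\nu R}$ meets the plane $\{u=U\}$, say at $y_\nu$. For this segment
$\Delta t=o(t_{a_\nu})$ by (i). By (ii), the values of $Q$ at both endpoints
are $o(t_{a_\nu}\Delta u)$. Substituting
$\lambda=(U-u(a_\nu,b))/\Delta u$ in (\ref{chord}) gives
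$$Q(y_\nu)-Q(a_\nu,b)=o\bigl(t_{a_\nu}(U-u(a_\nu,b))\bigr)
=o\bigl(\beta^*\mu(a_\nu,b)\bigr)~.$$
Apply Lemma \ref{between} to $y_1,y_2$ and to the point of the long chord of
row $a$ in the plane $\{u=U\}$. By (\ref{long}),
\begin{equation}
\label{last}
\alpha(a)\lesssim\max_{\nu=1,2}\frac{|Q(a_\nu,b)|}{\mu(a_\nu,b)}+o(\beta^*)~.
\end{equation}

{\it Step 4: conclusion.} By (\ref{short}) and (\ref{last}),
$\alpha(a)\lesssim\max\{\beta(b_1),\beta(b_2)\}$ for all inner $a$ and
$b_1<b_2$. As $\beta$ is monotone, $\alpha(a)\lesssim\beta(b)$ for all inner
$a,b$. By symmetry $\beta(b)\lesssim\alpha(a)$. So there is an $M\geq0$ with
$\alpha(a)\asymp\beta(b)\asymp M$ for all inner $a,b$.

If $M=0$, then $Q$ vanishes on the long chords of all inner rows,
contradicting the strict inequalities of Lemma \ref{between}. So $M>0$, and
by (\ref{short}) $Q/\mu\lesssim M$ at all inner entries. By (iii) and Lemma
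\ref{types}, for every inner entry there is another one at which $|Q|/\mu$
is infinitely larger. Hence $Q/\mu\ll M$ at all inner entries. Now
(\ref{last}) gives $M\ll M$, a contradiction. \enp

\section{Piercing a Positive Fraction}
\label{s:frac}

Although line transversals of general convex sets satisfy no fractional
Helly theorem, those of polytopes with boundedly many vertices do. The
following is due to Matou\v{s}ek \cite{M04}. It holds for all set systems
whose dual shatter function is $o(n^m)$, and we state it for semialgebraic
sets.

\begin{theorem}[Matou\v{s}ek]
\label{mat}
Let $m\geq D+1$, and let $T_1,\ldots,T_n$ be nonempty semialgebraic subsets
of $\R^D$ of description complexity at most $s$.
\begin{itemize}
\item[(i)] If at least $\alpha\binom nm$ of the $m$-tuples of these sets
intersect, where $\alpha>0$, then some point lies in at least $\beta n$ of
them, where $\beta=\beta(\alpha,m,s)>0$.
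\item[(ii)] If $n\geq N\geq m$, and among any $N$ of the sets some $m$
intersect, then the sets can be pierced by $C(N,m,s)$ points.
\end{itemize}
\end{theorem}

Describe a flat of positive codimension in $\R^d$ by a point and a basis of
its direction space. This takes at most $d^2$ real parameters. By quantifier
elimination, the flats of a given dimension that meet a semialgebraic set of
bounded complexity form a semialgebraic set of bounded complexity. So
Theorem \ref{mat} applies to transversals of such sets, with $m=d^2+1$.

\pf{Proof of Theorems \ref{main} and \ref{high}} Let $m=d^2+1$, and let $N$
be given by Theorem \ref{array}. Fix a point $p(A,B)\in A\cap B$ for each
$A\in\cA$ and $B\in\cB$. Choose $A_1,\ldots,A_N\in\cA$ and
$B_1,\ldots,B_N\in\cB$ independently and uniformly at random, and consider
the array $(p(A_a,B_b))$. One of the two alternatives of Theorem \ref{array}
holds with probability at least $\frac12$, say the one for rows. Then some
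fixed $m$ rows have a transversal of codimension $k$ with probability at
least $\alpha=\frac12\binom Nm^{-1}$. Fix $B_1,\ldots,B_N$ so that the
conditional probability of this event is at least $\alpha$, and let
$$P_A=\conv\{p(A,B_1),\ldots,p(A,B_N)\}\subset A~.$$

Write $n=|\cA|$. For at least $\alpha n^m$ of the ordered $m$-tuples from
$\cA$, the corresponding polytopes $P_A$ have a transversal of codimension
$k$. At most $m^2n^{m-1}$ ordered tuples contain a repetition. If
$n\geq2m^2/\alpha$, then at least $\frac\alpha2\binom nm$ of the $m$-subsets
have such a transversal. By Theorem \ref{mat}(i), one flat of codimension
$k$ meets at least $\beta n$ of the polytopes, where $\beta>0$ depends only
on $d,k,l$. If $n<2m^2/\alpha$, take any flat of codimension $k$ that meets
a member of $\cA$. \enp

\pf{Proof of Theorem \ref{bounded}} (i) Apply Theorem \ref{main} repeatedly,
each time deleting the sets met by the chosen line. Every step removes at
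least a $\gamma$-fraction of one of the families. So one of them is
exhausted after $O(\log(|\cA|+|\cB|))$ steps.

(ii) Let $m=10$, and let $N$ be given by Theorem \ref{array} for $(3,2,2)$.
We may assume that both families have at least $N$ members. If among any $N$
members of $\cA$ some $m$ have a line transversal, then Theorem
\ref{mat}(ii) applies to $\cA$. Otherwise, fix $A_1,\ldots,A_N\in\cA$, no
$m$ of which have a line transversal, and for $B\in\cB$ let
$$P_B=\conv\{p(A_1,B),\ldots,p(A_N,B)\}\subset B~.$$
By Theorem \ref{array}, among any $N$ of these polytopes some $m$ have a
line transversal. By Theorem \ref{mat}(ii) the polytopes $P_B$, and hence
the members of $\cB$, can be pierced by a bounded number of lines. \enp

\noindent {\bf Remark:} Generic flats of dimension $\lceil d/2\rceil$ in
$\R^d$ intersect pairwise, while a flat of codimension larger than
$\lceil d/2\rceil$ meets only boundedly many of them. For pairwise
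intersecting families, the codimension $2$ obtained above is therefore
optimal when $d=3$ and $d=4$. We do not know whether codimension
$\lceil d/2\rceil$ can be attained for $d\geq5$.

\end{document}
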